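\documentclass[reqno,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[a4paper,hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Mod}{\mathcal{M}}
\newcommand{\ee}{\mathbf{e}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title[Closed geodesics on Finsler surfaces of finite area]
{Closed geodesics on complete Finsler surfaces of finite area}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the closed geodesics of a complete non-compact Finsler surface of finite Holmes--Thompson area are not contained in any compact set. In particular, there are infinitely many of them, whether or not the metric is reversible; for the cylinder this answers a question of Victor Bangert. The locally convex neighborhoods of infinity used in the reversible case are replaced by a trapping property of pseudoholomorphic curves, which comes from Poincar\'e recurrence.
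\end{abstract}
\maketitle

\section{Introduction}

How many closed geodesics a surface must carry depends on whether its metric is reversible. Every Riemannian two-sphere has infinitely many \cite{Fra92,Ban93}, whereas Katok found irreversible Finsler two-spheres with only two \cite{Kat73}, the least possible number \cite{BL10}. A complete non-compact surface may have none. However, the work of Thorbergsson \cite{Tho78} and Bangert \cite{Ban80} shows that a complete non-compact Riemannian surface of finite area has infinitely many closed geodesics, the hard cases being the plane, the cylinder and the M\"obius band. Burns and Matveev raise the possibility that Katok's phenomenon never occurs on non-compact Finsler manifolds of finite volume. They also record a question of Bangert, who asked whether an irreversible Finsler cylinder of finite area can have no closed geodesic at all \cite[Section~2.3 and Question~2.3.2]{BM21}. In this article we settle the problem for all surfaces.

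Surfaces are connected and have no boundary. Finsler metrics are smooth and strongly convex away from the zero section, and need not be reversible. A Finsler metric is \emph{complete} if its geodesics are defined for all positive and negative times. Its \emph{area} is the Holmes--Thompson area, that is, the symplectic volume of the unit codisc bundle divided by $\pi$.

\begin{thm}\label{thm:main}
Let $(M,F)$ be a complete non-compact Finsler surface of finite area. Then no compact subset of $M$ contains all the closed geodesics of $F$.
\end{thm}

\begin{cor}
Every complete non-compact Finsler surface of finite area, in particular every such plane, cylinder or M\"obius band, has infinitely many closed geodesics with distinct images.
\end{cor}

Adding a small one-form to a Riemannian norm translates the unit codiscs, so it does not change the area. The geodesics of the resulting Randers metric are magnetic geodesics, and we obtain:

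\begin{cor}
Let $M$ be a complete non-compact Riemannian surface of finite area and let $\beta$ be a bounded one-form on $M$. For every $v>\sup|\beta|$, the magnetic field $\ud\beta$ has infinitely many closed magnetic geodesics of speed $v$.
\end{cor}

A bounded Euclidean annulus and the Euclidean plane show that neither completeness nor finiteness of the area can be dropped. The choice of the area also matters, although it does not in the reversible case. Let $S^1:=\R/\Z$ and consider the metric on $S^1\times\R$ whose dual norm is
\begin{equation*}
 F^*(\theta,z,p_\theta,p_z)=\sqrt{p_z^2+p_\theta^2\cosh^2z}-p_\theta\sinh z .
\end{equation*}
It is complete because $F^*(\pm\ud z)=1$. Its unit discs are translates of those of $\ud z^2+\ud\theta^2/\cosh^2z$, so its Busemann--Hausdorff area is $\pi$. On $\{F^*=1\}$ the momentum $p_\theta$ is conserved and
\[
 \dot p_z=p_\theta\cosh z\,\big(p_z^2+p_\theta^2\cosh^2z\big)^{-1/2}.
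\]
Thus $p_z$ is strictly monotone if $p_\theta\neq0$, and $\dot z=\pm1$ if $p_\theta=0$. There is no closed geodesic. For complete metrics, the answer to Bangert's question is therefore no for the Holmes--Thompson area, and yes for the Busemann--Hausdorff area.

Our strategy comes from the article of Allais and Soethe \cite{AS20}, which builds on \cite{Ban80}. They show that various hypotheses force the ends of a Riemannian cylinder or plane to have locally convex neighborhoods. In particular, they produce convex boundaries from shortest loops in regions free of closed geodesics. Convex neighborhoods trap the gradient flow of the energy, so that a minimax over loops of large winding number cannot escape to infinity. As they point out, the construction breaks down for irreversible metrics, since a geodesic is then a barrier only for curves running in the same direction. We keep the scheme, in which the absence of closed geodesics creates a trap and the trap localizes a minimax, but we trap pseudoholomorphic curves instead of gradient lines (see Section~\ref{se:prelim} for the terminology).

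\begin{thm}\label{thm:trapintro}
Let $M$ be a complete Finsler plane or cylinder of finite area, with unit cotangent bundle $Y$, and let $E\simeq S^1\times[0,\infty)$ be an end that meets no closed geodesic. For every $A>0$ there are $t_*,h>0$ with the following property. If a holomorphic piece in $\R\times Y$ between two levels $b'<b$ has a top of length at most $A$ lying over $S^1\times(t_*,\infty)$, then it lies over $E$ at all levels above $b'+h$.
\end{thm}

The reason is that a holomorphic curve is crossed by the geodesic flow in one direction only. A curve arriving from infinity would carry a positive flux. Recurrence, together with the existence of short loops in the end, forces this flux to vanish.

Let us place these results among earlier ones. For Riemannian surfaces of finite area, Croke \cite{Cro88} and Beach--Rotman \cite{BR19} bounded the length of the shortest closed geodesic. In arbitrary dimension, closed geodesics were found by Benci--Giannoni \cite{BG92} and Asselle--Mazzucchelli \cite{AM17}, and periodic orbits of more general non-compact systems in \cite{BPRV,SZ16,Gon20}. These results need assumptions on the topology and on the geometry at infinity which do not follow from finiteness of the area. To our knowledge, not even one closed geodesic was known to exist on a general complete Finsler plane or cylinder of finite area. Several of our tools are borrowed. Holomorphic curves in symplectizations were introduced by Hofer \cite{Hof93}, and their use as surfaces transverse to the flow is due to Hofer--Wysocki--Zehnder \cite{HWZ98}. Our estimates on level sets are in the spirit of \cite{FH23,CGP24}. The boundary value problem of Section~\ref{se:annuli} combines boundary conditions used by Abbondandolo--Schwarz \cite{AS06} and Cieliebak--Latschev \cite{CL09}.

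\subsection*{Organization of the paper}
Section~\ref{se:prelim} collects notation and standard facts. In Section~\ref{se:curves}, we study holomorphic curves over an end without closed geodesics. In Section~\ref{se:annuli}, we turn a homotopy of loops into a family of holomorphic annuli. In Section~\ref{se:trap}, we prove Theorem~\ref{thm:trapintro}. Theorem~\ref{thm:main} is proved for the cylinder in Section~\ref{se:cylinder}, for the plane in Section~\ref{se:plane}, and for the remaining surfaces in Section~\ref{se:other}.

\section{Preliminaries}\label{se:prelim}

From now on, $(M,F)$ is a complete non-compact Finsler surface of finite area.

\subsection{The geodesic flow}
Let $\Theta=p\,\ud q$ be the Liouville form of $T^*M$ and let $\pi$ be the projection to $M$. The restriction $\lambda$ of $\Theta$ to $Y:=\{F^*=1\}$ is a contact form, with kernel $\xi$. Its Reeb vector field $X$ generates the geodesic flow $\phi_s$, which preserves the finite measure $\lambda\wedge\ud\lambda$. By the Hopf--Rinow theorem, loops of bounded length that meet a given compact set stay in a compact set.

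An \emph{end} is a closed subset $E\subset M$ identified with $S^1\times[0,\infty)$, with coordinates $(\theta,z)$. It is \emph{aperiodic} if no closed geodesic meets it. The set $\{z>t\}$ is a subset of $E$, and $\{z\leq t\}$ denotes its complement in the whole surface. For $I\subset[0,\infty)$, let $Y_I\simeq T^2\times I$ be the part of $Y$ over $S^1\times I$. A class in $H_1(Y_{[0,\infty)})\simeq\Z^2$ is determined by its \emph{winding number} $\int\ud\theta$ and by the total turning of the velocity in the coordinates $(\theta,z)$. We denote by $\ee$ the class with winding number $1$ and turning $0$. Since $\phi_{[-A,0]}(Y_{\{t\}})$ is compact, for all $A,t$ there is $t'>t$ such that
\begin{equation}\label{eq:far}
 \phi_{[0,A]}\big(Y_{[t',\infty)}\big)\subset Y_{(t,\infty)}.
\end{equation}

\subsection{Short loops}

\begin{lem}\label{lem:short}
Let $E$ be an end and let $\varepsilon>0$.
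\begin{enumerate}[(i)]
\item For every $t$, the set $\{z>t\}$ contains a loop of winding number $1$ whose length is less than $\varepsilon$ in both directions.
\item If $E$ is aperiodic, it contains a loop $\alpha$ of winding number $1$ which, for every $R$, is homotopic to a loop of $\{z>R\}$ through loops of $E$ of length less than $\varepsilon$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Choose a Riemannian metric $g$ whose norm lies between $F(v)+F(-v)$ and twice this quantity. It is complete. If $D$ is a unit codisc of $F$, the unit codisc of $g$ lies in $2(D-D)$, and $|D-D|\leq6|D|$ by \cite{RS57}. Hence $g$ has finite area. By the coarea formula, a smooth proper function $M\to[0,\infty)$ with bounded gradient has arbitrarily high regular levels of $g$-length less than $\varepsilon$. A high level separates the circle $\{z=t\}$ from infinity in $E$, so one of its components is the required loop.

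(ii) We may assume that loops of $E$ of winding number $1$ and length less than $\varepsilon$ lie in $\{z>1\}$. Take $\alpha$ from (i), and consider all the loops joined to $\alpha$ through loops of length less than $\varepsilon$. They lie in $E$. If they all met $\{z\leq R\}$, they would stay in a compact set. A minimizing sequence of broken geodesics among them would then converge to a local minimum of the length, which is a closed geodesic in $E$.
\end{proof}

We also use Bangert's way of moving an iterated loop one turn at a time \cite{Ban80,BK83}. If $\alpha_-$ and $\alpha_+$ are freely homotopic loops of length at most $\varepsilon$, there is $C$ such that, for all $n\geq 1$,
\begin{equation}\label{eq:Bangert}
 \alpha_-^n\text{ and }\alpha_+^n\text{ are homotopic through loops of length at most }n\varepsilon+C.
\end{equation}
Indeed, choose a path $\omega$ and a based homotopy from $\alpha_-$ to $\omega\alpha_+\omega^{-1}$, and pass successively through the loops $\alpha_-^{n-k}\omega\alpha_+^{k}\omega^{-1}$. The loop $\alpha_-$ may be constant. All our homotopies can be taken smooth.

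\subsection{Holomorphic curves}\label{se:hol}
Fix once and for all a complex structure $J$ on $\xi$ compatible with $\ud\lambda$. Extend it to $\R\times Y$ by $J\partial_a=X$, where $a$ is the coordinate of $\R$, and use the metric $\ud a^2+\lambda^2+\ud\lambda(\cdot,J\cdot)$. Holomorphic curves $u=(a,y)$ are assumed to have no constant component. The forms $u^*(\ud a\wedge\lambda)$ and $u^*\ud\lambda$ are non-negative and their sum is the area form. The \emph{energy} of $u$ is $\En(u):=\int u^*\ud\lambda$. Since $u^*\ud\lambda\geq0$, all transverse intersections of $y$ with orbits of $X$ are positive.

Values of $a$ are called \emph{levels}. At a regular level $b$, the \emph{slice} $\{a=b\}$ is oriented as the boundary of $\{a\leq b\}$. The form $\lambda$ is positive on it, and its integral is called the \emph{length} of the slice. A \emph{piece} between the levels $b'<b$ is a compact holomorphic curve in $[b',b]\times Y$ whose boundary consists of its slices at $b$ (the \emph{top}) and at $b'$ (the \emph{bottom}), both regular. The function $e^a$ is subharmonic, so every component of a piece meets the top. By Stokes' theorem, the length of the top is the length of the bottom plus the energy.

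In particular, a piece $u$ between $b-1$ and $b$ whose top $\Gamma$ has length at most $A$ has area at most $2A$. Its slices are homologous, so every closed one-form $\vartheta$ on $Y$ satisfies
\begin{equation}\label{eq:class}
 \Big|\int_\Gamma\vartheta\Big|=\Big|\int u^*(\ud a\wedge\vartheta)\Big|\leq2A\sup_{\operatorname{im}y}|\vartheta|.
\end{equation}

We will use two standard results.

\emph{Monotonicity} \cite{Sik94}. In a region of bounded geometry, a holomorphic curve that passes through the center of a ball of small radius $r$, and is proper in this ball, has area at least $cr^2$ in it, where $c>0$ depends only on the geometry. This remains true for curves with boundary on a fixed Lagrangian submanifold.

\emph{Compactness} \cite[Proposition~3.3]{Tau98}. In a symplectic four-manifold with a compatible almost complex structure, a sequence of proper holomorphic curves with locally bounded area has a subsequence that converges on compact sets, both as currents and as point sets, to a proper holomorphic curve with multiplicities (possibly empty).

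\section{Holomorphic curves over an aperiodic end}\label{se:curves}

\subsection{Area and energy}
Away from periodic orbits, the energy controls the area.

\begin{lem}\label{lem:area}
Let $A>0$, let $Q\subset Y$ be a compact set meeting no closed orbit of period at most $A$, and let $U$ be an open set containing $\phi_{[0,A]}(Q)$. There are $C,\delta,h>0$ with the following properties. Let $I$ be an open interval and let $u$ be a proper holomorphic curve in $I\times U$, almost all of whose slices have length at most $A$.
\begin{enumerate}[(i)]
\item The area of $u$ in $I\times Q$ is at most $C\En(u)$.
\item If $\En(u)<\delta$ and $(b-1,b+1)\subset I$, then $u$ misses $\{b\}\times Q$.
\item If $\En(u)\leq A$, every subinterval of $I$ of length $h$ contains an interval $I'$ of length $2$ such that $u$ misses $I'\times Q$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\gamma$ be a component of a regular slice, of length $\ell\leq A$, passing through a point $x\in Q$. Parametrize it so that $\gamma(0)=x$ and $\dot\gamma=X+w$ with $w\in\xi$, and put $D:=\int|w|$. By Gronwall's lemma, there are $D_0,C_1>0$ such that, if $D\leq D_0$, then for $s\geq0$ the point $\gamma(s)$ stays in a fixed compact subset of $U$ and within $C_1D$ of $\phi_s(x)$. In this case $\gamma$ is a circle, by properness, and
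\[
 \operatorname{dist}(x,\phi_\ell(x))\leq C_1D .
\]
The left side is at least $c\ell$ for a uniform $c>0$, because $Q$ is compact, $X$ does not vanish and no point of $Q$ has period at most $A$. If $D>D_0$, then $\ell\leq AD/D_0$. So $\ell\leq C_2D$ in both cases, and the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:slice}
 \ell\leq C_2^2\int_\gamma|w|^2 .
\end{equation}
At a regular point of $a$, the Cauchy--Riemann equation gives $u^*\ud\lambda=|w|^2u^*(\ud a\wedge\lambda)$. Summing \eqref{eq:slice} over the components that meet $Q$ and integrating over the levels, we bound the integral of $\ud a\wedge\lambda$ over $u^{-1}(I\times Q)$ by $C_2^2\En(u)$. This proves (i).

A small compact neighborhood of $Q$ satisfies the same hypotheses. Applying (i) to it, we deduce (ii) from monotonicity. Finally, among more than $A/\delta$ disjoint intervals of length $4$, one carries energy less than $\delta$, so (iii) follows from (ii).
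\end{proof}

\subsection{The class of a curve crossing the end}
Let $E$ be an aperiodic end. An \emph{$(A,t,t')$-curve} is a proper holomorphic curve $u=(a,y)$ in $\R\times Y_{(t,t')}$ such that $a$ is bounded, $\En(u)\leq A$, and almost all slices have length at most $A$. Its restriction over a smaller interval is a curve of the same kind. For a regular value $\tau$ of $z\circ u$, let $\partial_\tau u$ be the cycle $\{z=\tau\}$, oriented as the boundary of $\{z\leq\tau\}$. We set
\[
 \kappa(u):=[\partial_\tau u]\in H_1(Y_{[0,\infty)}),\qquad \Lambda_u(\tau):=\int_{\partial_\tau u}\lambda .
\]
The class $\kappa(u)$ does not depend on $\tau$, and $\Lambda_u$ is non-decreasing. With a suitable orientation of $T^2$, the intersection number of $y$ with a loop $c$ of $Y_{(t,t')}$ is the intersection product $\kappa(u)\cdot[c]$ in $H_1(T^2)$.

\begin{lem}\label{lem:winding}
For all $A>0$ and $t\geq 0$ there are $t'>t$ and $m_0$ such that every $(A,t,t')$-curve satisfies $\kappa(u)=m\ee$ with $|m|\leq m_0$.
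\end{lem}

\begin{proof}
By \eqref{eq:far}, choose $t_1$ so that $Q:=Y_{[t_1-3,t_1+3]}$ satisfies $\phi_{[0,A]}(Q)\subset Y_{(t,\infty)}$. For large $t'$, Lemma~\ref{lem:area} bounds the area over $Q$ of all $(A,t,t')$-curves, independently of $t'$. This bounds $\kappa(u)$, whose coordinates are integrals of fixed two-forms supported in $Q$. If the lemma fails, there are therefore $(A,t,t_j')$-curves $u_j=(a_j,y_j)$ with $t_j'\to\infty$ and with the same class $\kappa\notin\Z\ee$. We will intersect them with geodesics that wind many times around $E$.

\emph{Winding geodesics.} In the half-plane $\R\times[t_1,\infty)$ covering $\{z\geq t_1\}$, take a shortest path from $(0,t_1)$ to $(k,t_1)$. By Lemma~\ref{lem:short}(i), its length is $o(k)$ as $k\to+\infty$. Its excursions into the interior are embedded geodesic arcs with endpoints on the boundary. Suppose that their $\theta$-displacements were bounded above, uniformly in $k$. The excursions with positive displacement would then have bounded length, by minimality, and so would stay at bounded height. There we have $\ud\theta\leq CF$, so $k$ would be at most $C$ times the length of the path, which is false.

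Hence there are embedded geodesic arcs $\eta_k$ in the half-plane, meeting the boundary exactly at their endpoints, whose displacements $n_k$ tend to $+\infty$. Their total turning is bounded, by Hopf's Umlaufsatz. We view them as orbit segments in $Y$, and assume that their initial and final points converge to points $x,x'\in Y_{\{t_1\}}$.

\emph{Closing them up.} By monotonicity and the area bound, the levels at which $u_j$ meets $Y_{[t_1-2,t_1+2]}$ are covered by a bounded number of intervals of length $2$. Translate the center of each interval to $0$ and apply the compactness theorem. Along a subsequence, we get finitely many limit curves in $\R\times Y_{(t_1-3,t_1+3)}$, each of finite area. The strip $\R\times\phi_{(-s_0,s_0)}(x)$, with $s_0$ small, is holomorphic and has infinite area. By unique continuation, it meets the limit curves in a countable set. So there is a small $s$ such that $\phi_s(x)$ is not in the projection of any limit curve. Some ball $B$ around $\phi_s(x)$ is then missed by $y_j$ for all large $j$. In the same way we get a ball $B'$ around a point $\phi_{s'}(x')$.

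For large $k$, a slight extension or shortening of $\eta_k$ runs from $B$ to $B'$. Close it to a loop $c_k$, using paths in these balls and a fixed path in the interior of $Q$ between their centers. Then $[c_k]=n_k\ee+O(1)$. For fixed $k$ and large $j$, the intersection number of $y_j$ with the orbit segment is non-negative. Its intersection number with the fixed path does not change when the path is slightly translated in $T^2\times\R$. Averaging over the translations expresses this number as the integral over $u_j$ of a fixed bounded two-form supported in $Q$. It is therefore bounded independently of $j$ and $k$.

Thus $\kappa\cdot[c_k]$ is bounded below, and so $\kappa\cdot\ee\geq0$. The same argument with displacements tending to $-\infty$ gives $\kappa\cdot\ee\leq0$. Hence $\kappa\in\Z\ee$, a contradiction.
\end{proof}

\subsection{Recurrence}
The next lemma cuts off $\ud\lambda$ at infinity while keeping it closed. The point is that the error is supported in a region chosen in advance.

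\begin{lem}\label{lem:form}
For all $t,\varepsilon>0$ there is a continuous two-form $\Omega=f\,\ud\lambda+\zeta$ on $Y_{[0,\infty)}$, compactly supported and closed in the sense of distributions, such that $0\leq f\leq1$, $f=1$ on $Y_{[0,t]}$, $\zeta$ is supported in $Y_{[t,t+1]}$, and $|\zeta|\leq\varepsilon$.
\end{lem}

\begin{proof}
Let $\chi:Y\to[0,1]$ be smooth, equal to $1$ over $\{z\leq t\}$, and zero exactly on $Y_{[t+1,\infty)}$. For $T>0$ put
\[
 g_T(x):=\min_{0\leq s\leq T}\int_{s-T}^{s}\chi(\phi_r(x))\,\ud r,\qquad f_T:=\min(1,\chi+g_T).
\]
These functions are locally Lipschitz. The restriction of $f_T$ to $Y_{[0,\infty)}$ has compact support, by \eqref{eq:far}. The union of $[0,s]$ with an interval of length $T$ containing $0$ includes an interval of length $T$ containing $s$, and conversely. Therefore
\[
 |g_T(\phi_s(x))-g_T(x)|\leq\int_0^s\chi(\phi_r(x))\,\ud r ,
\]
that is, $|Xg_T|\leq\chi$. So $Xf_T$ is supported in $Y_{[t,t+1]}$ and is bounded independently of $T$. It vanishes almost everywhere on $\{g_T\geq1\}$.

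By the Poincar\'e recurrence theorem, for almost every $x$ with $\chi(x)>0$, the integral of $\chi$ diverges along both half-orbits of $x$. For such $x$ we have $g_T(x)\to\infty$ as $T\to\infty$. Hence $Xf_T\to0$ in $L^4$.

Now $\ud(f_T\,\ud\lambda)=(Xf_T)\,\lambda\wedge\ud\lambda$. Its integral is zero by Stokes' theorem, because $\ud\lambda$ integrates to zero on the torus $Y_{\{t\}}$. On a smooth bounded connected domain of $\R^3$, the divergence has a bounded right inverse from the $L^4$ functions of mean zero to $W^{1,4}_0$ \cite{Bog79}. Since $Y_{(t,t+1)}$ is diffeomorphic to such a domain, there are two-forms $\zeta_T$ tending to $0$ in $W_0^{1,4}(Y_{(t,t+1)})$ with $\ud\zeta_T=-\ud(f_T\,\ud\lambda)$. Extended by zero, they are continuous and tend to $0$ uniformly, by the Sobolev embedding. Take $T$ large.
\end{proof}

\section{A minimax family of annuli}\label{se:annuli}

\subsection{Necks}
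Let $N$ be a cylinder with two disjoint ends or a plane with one end, the complement of the ends being relatively compact. Fix a Riemannian norm $|\cdot|$ on $N$ given by $\ud\theta^2+\ud z^2$ on the ends; on the cylinder we take the flat product metric.

Consider a smooth family $(G_a)_{a\in\R}$ of Finsler metrics on $N$, independent of $a$ for $a\leq0$ and for $a\geq L$. Assume that outside a compact set they all equal $\nu|\cdot|$ for a constant $\nu>0$, and that $|\partial_a\log G_a^*|\leq\eta<1$. Let $P$ be the bundle of rays of $T^*N$, and let $\lambda_a$ be the contact form on $P$ defined by $G_a$. The hypersurfaces $\{G_a^*=e^a\}$ identify $T^*N\setminus N$ with $\R\times P$, in such a way that $\Theta=e^a\lambda_a$. We put $a=-\infty$ on the zero section. Let $J$ be an almost complex structure on $T^*N$, compatible with $\ud\Theta$, such that:
\begin{itemize}
\item on $\{0\leq a\leq L+2\}$, it preserves the contact planes and maps $\partial_a$ to the Reeb field of $\lambda_a$;
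\item over the complement of a compact subset of $N$, it is invariant under translations in $(\theta,z)$ and standard for large $|p|$.
\end{itemize}
We call these data a \emph{neck} of height $L$ and rate $\eta$. The conditions on $J$ are fiberwise contractible, so $J$ can be prescribed on suitable closed subsets. The neck \emph{agrees with $F$} over a subset of $M$, at given levels in $[0,L]$, if there $G_a=F$ and $J$ is the structure of Section~\ref{se:hol}.

Slices and pieces in $\{0<a<L\}$ are defined as before, with length $\int\lambda_a$ and energy $\int\ud_P\lambda_a$. The function $e^a$ is still subharmonic, since $\Theta=-\ud(e^a)\circ J$. On $\R\times P$ we have
\begin{equation}\label{eq:rate}
 \ud(\lambda_a)=\ud_P\lambda_a+g\,\ud a\wedge\lambda_a,\qquad|g|\leq\eta .
\end{equation}

\subsection{The family}
Fix a neck, and a smooth family $(q_\sigma)_{\sigma\in[0,1]}$ of loops in $N$ of $G_L$-length at most $A/4$. Assume that $q_1$ runs $n\geq1$ times, at constant speed, around a circle $\{z=\text{const}\}$ in the translation invariant part of an end $E$. If $N$ is a cylinder, assume that $q_0$ is a loop of the same kind in the other end. If $N$ is a plane, assume that $q_0$ is constant. A map $u:[0,S]\times S^1\to T^*N$ is called \emph{tall} if it sends some circle $\{s_0\}\times S^1$ into $\{a>L\}$.

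\begin{prop}\label{prop:family}
Let $R,\ell_0>0$. There are $S>1$ and a $C^\infty$-compact set $\Mod$ of pairs $(\sigma,u)$, where $\sigma\in[0,1]$ and $u:[0,S]\times S^1\to T^*N$ maps $\{0\}\times S^1$ to the zero section, with the following properties.
\begin{enumerate}[(i)]
\item The part of $u$ in $\{a\leq L\}$ is holomorphic and has symplectic area at most $\frac34Ae^L$.
\item If the loop $u(0,\cdot)$ has Riemannian length at least $\ell_0$, then $u$ is tall.
\item If $\sigma=1$, then $u$ lies over the part $\{z>R\}$ of $E$, and $u(0,\cdot)$ has winding number $n$. If $\sigma=0$, then $u$ lies over the part $\{z>R\}$ of the other end when $N$ is a cylinder, and is constant when $N$ is a plane. For every $\sigma$, the loop $u(0,\cdot)$ is homotopic to $q_1$.
\item Every open and closed subset of $\Mod$ that contains all the pairs with $\sigma=1$ contains a pair with $\sigma=0$.
\end{enumerate}
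\end{prop}

\begin{proof}
Prolong the family to $\sigma\geq1$ by translating $q_1$ to infinity, and likewise to $\sigma\leq0$ in the case of the cylinder. At the end we restrict it to a large compact interval, which we rename $[0,1]$.

Put $r:=G_L^*$ and $\rho:=e^L$, and choose $\mu>\max G_L(\dot q_\sigma)$. Let $H:=\psi(r)$, where $\psi$ is smooth and convex, vanishes for $r\leq2\rho$, and equals $\mu(r-3\rho)$ for $r\geq4\rho$. Define $X_H$ by $\ud\Theta(\cdot,X_H)=\ud H$. Let $\Mod$ be the set of solutions of
\begin{equation}\label{eq:Floer}
 \partial_su+J(\partial_tu-X_H)=0,\qquad u(0,t)\in N,\qquad u(S,t)\in T^*_{q_\sigma(t)}N .
\end{equation}

\emph{Energy.} The action $\int(\Theta-H\,\ud t)$ of the loop $u(s,\cdot)$ vanishes at $s=0$ and has derivative $\int|\partial_su|^2\ud t$. Since $\psi(r)\geq\mu\max(r-3\rho,0)$, we get
\[
 \iint|\partial_su|^2\leq\int_{s=S}\big(rG_L(\dot q_\sigma)-\psi(r)\big)\ud t\leq3\rho\int G_L(\dot q_\sigma)\,\ud t\leq\tfrac34A\rho .
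\]
This proves (i). It also shows that $u$ is constant if $q_\sigma$ is.

\emph{Compactness.} We first bound $r$, following \cite[Lemma~7.2]{AbS10}. Let $\rho'\in(5\rho,6\rho)$ be a regular value of $r\circ u$ and of its restriction to $s=S$, and let $Z:=\{r\circ u\geq\rho'\}$. By Stokes' theorem,
\[
 \iint_Z|\partial_su|^2=\int_{\partial Z}(u^*\Theta-\mu r\,\ud t).
\]
On $\{s=S\}$ the integrand is negative, by the choice of $\mu$. On the rest of $\partial Z$, the equation and the identity $\Theta\circ J=\ud r$ show that it is the outward normal derivative of $r\circ u$, which is negative too. So $Z$ is empty.

Thus the solutions stay in $\{r\leq6\rho\}$, where the geometry is bounded. No sphere or disc can bubble off, since $\ud\Theta$ is exact and $\Theta$ vanishes on the fibers and on the zero section. The usual rescaling argument and elliptic estimates \cite{MS12} then bound all the derivatives of $u$, uniformly in $\sigma$ and in $S\geq1$. In particular, $\Mod$ is compact over compact intervals of parameters.

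\emph{Proof of (ii) and (iii).} There is $s_0\in[1,S]$ with $\int|\partial_su(s_0,t)|^2\ud t\leq A\rho/(S-1)$. If $u$ is not tall, the loop $u(s_0,\cdot)$ meets $\{r\leq\rho\}$. In $\{r\leq2\rho\}$ we have $|\partial_tu|=|\partial_su|$. So for large $S$ this loop stays in $\{r\leq2\rho\}$, and its length and action are $O(S^{-1/2})$. The integral of $|\partial_su|^2$ over $[0,1]\times S^1$ is then $O(S^{-1/2})$. By the derivative bounds, the length of $u(0,\cdot)$ tends to $0$ as $S\to\infty$, uniformly in such $u$. We fix $S$ so large that (ii) holds. The diameters of the solutions are now uniformly bounded, so (iii) holds once the interval of parameters is large enough.

\emph{Proof of (iv).} For each $\sigma$, \eqref{eq:Floer} is the zero set of a smooth Fredholm section over the manifold of $W^{1,4}$ maps satisfying the boundary conditions. Its index is $0$. Indeed, the annulus has Euler characteristic $0$, and the Maslov index vanishes because one boundary condition is vertical and the other is transverse to the vertical. An open and closed subset of $\Mod$ therefore has, for each $\sigma$, a degree modulo $2$, which does not depend on $\sigma$ \cite{Sma65}. It is enough to show that the degree of the whole solution set is $1$ for large $\sigma$.

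For large $\sigma$, the solutions are those of the translation invariant problem on $T^*(S^1\times\R)$. Deform $(J,H)$ to $(J_{\mathrm{std}},0)$ through pairs $(J_c,cH)$, $c\in[0,1]$, with $J_c$ compatible, translation invariant and standard for large $|p|$. Write $u=(q,p)$. Since $H\geq0$ and $p(0,\cdot)=0$, the solutions satisfy
\[
 \iint|\partial_su|^2\leq C\int|p(S,t)|\,\ud t\leq C'\Big(\iint|\partial_su|^2\Big)^{1/2}.
\]
Their energy is thus bounded. As $X_H$ and its derivatives are bounded, we get derivative bounds as before, and the solutions form a compact set along the deformation. At $c=0$ the equation is affine in the $\mathbb{C}^2$-valued map $u-(q_\sigma,0)$. An element of the kernel of its linear part is holomorphic, real on one boundary circle and imaginary on the other. It has zero area by Stokes' theorem, so it vanishes. The index being $0$, there is exactly one solution, and it is regular.
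\end{proof}

\subsection{Main loops}\label{se:main}
We write $u$ for an element $(\sigma,u)$ of $\Mod$. Let $u$ be tall and let $b\in(0,L)$ be a regular value of $a\circ u$. Let $W_b$ be the closure of the component of $\{a\circ u<b\}$ that contains $\{0\}\times S^1$. It does not reach $s=S$.

No boundary circle of $W_b$ is contractible in $[0,S]\times S^1$. Indeed, such a circle would bound a disc outside $W_b$. Since $H$ vanishes on the circle, the integral of $|\partial_su|^2$ over the disc would be the integral of $\Theta$ over its boundary, which is negative because $a$ increases inwards. So $W_b$ is an annulus, bounded by $\{0\}\times S^1$ and a circle $\gamma_b$ that we call the \emph{main loop} at level $b$. Tallness and regularity of $b$ are open conditions on $u$, and $\gamma_b$ varies continuously with $u$.

If $0<b'<b$ are regular, then $W_b\cap\{a\geq b'\}$ is a piece with top $\gamma_b$, hence is connected. Its bottom consists of $\gamma_{b'}$ and of circles bounding discs in $W_b\cap\{a\leq b'\}$.

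For each tall $u$, choose a regular level $b_*\in(L-\frac14,L)$ and put $W:=W_{b_*}$. The symplectic area of $W$ is $e^{b_*}$ times the length of $\gamma_{b_*}$, so this length is at most $\frac34e^{1/4}A<A$. If $G_a$ is independent of $a$ for $a\geq b_0\geq 0$, then the part of $W$ above $b_0$ has energy at most $A$, and its slices have length at most $A$.

Given a compact set $Q\subset P$, we call a level $b<L-1$ \emph{quiet} if $b$ and $b-1$ are regular and $W$ misses $[b-1,b]\times Q$. Suppose that $Q$, $U$ and $h$ are as in Lemma~\ref{lem:area}, and that the neck agrees with $F$ over $\pi(U)$ above $b_0$. Then every subinterval of $(b_0,L-1)$ of length $h$ contains $[b-1,b]$ for some quiet level $b$.

\begin{lem}\label{lem:sides}
Let $N$ be a cylinder and let $\ell_0=1$, so that every $u\in\Mod$ is tall. Let $B\subset N$ be a compact annulus separating the two sets $\{z>R\}$, and let $I\subset(0,L)$ be an interval. Assume that every $u\in\Mod$ has a regular level in $I$ whose main loop lies over $N\setminus B$. Then some $u\in\Mod$ has two regular levels in $I$ whose main loops lie over different components of $N\setminus B$.
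\end{lem}

\begin{proof}
Otherwise each $u$ determines one component of $N\setminus B$. This component is a locally constant function of $u$, which contradicts Proposition~\ref{prop:family}(iii) and (iv).
\end{proof}

\section{Proof of the trapping theorem}\label{se:trap}

Let $E$ be an aperiodic end. We first construct curves with small flux that cross $E$.

\begin{lem}\label{lem:reference}
For every $\varepsilon>0$ there is $t$ such that, for every $t'>t$, there is an $(\varepsilon,t,t')$-curve $w$ with $|\Lambda_w|\leq\varepsilon$ whose class $\kappa(w)$ has winding number $\pm1$.
\end{lem}

\begin{proof}
Take $\alpha$ from Lemma~\ref{lem:short}(ii), applied to $\varepsilon/4$, and take $t_0$ such that $z<t_0-1$ on $\alpha$. By \eqref{eq:far}, choose $t$ with $\phi_{[0,\varepsilon]}(Y_{[t,\infty)})\subset Y_{(t_0,\infty)}$. Given $t'$, put $Q:=Y_{[t,t']}$ and choose $R$ so that $U:=Y_{(t_0,R)}$ contains $\phi_{[0,\varepsilon]}(Q)$. Let $h$ be given by Lemma~\ref{lem:area} with $A=\varepsilon$.

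View $E$ as a subset of $N:=S^1\times\R$. Join $\alpha$ to a loop $\alpha'$ of $\{z>R+1\}$ through loops of $E$ of length less than $\varepsilon/4$. Put
\begin{equation}\label{eq:cut}
 G:=\chi F+(1-\chi)\nu|\cdot| ,
\end{equation}
where the cut-off function $\chi$ equals $1$ for $t_0\leq z\leq R$ and is supported in $t_0-1<z<R+1$. For small $\nu$ we have $G\leq F$ along the homotopy. Moreover, $\alpha$ and $\alpha'$ can be joined to circles in the two ends of $N$ through loops of $G$-length less than $\varepsilon/4$. Take a neck with $G_a=G$, of height $L=2h+1$, that agrees with $F$ over $S^1\times[t_0,R]$. Apply Proposition~\ref{prop:family} with $n=1$, $A=\varepsilon$ and $\ell_0=1$.

Every $u\in\Mod$ has quiet levels in $(0,h)$ and in $(h,2h)$. By Lemma~\ref{lem:sides}, some $u$ has main loops on both sides of $S^1\times[t,t']$ at levels in $(h,2h)$. Let $b'\in(0,h)$ be quiet for this $u$. One of these two main loops, say $\gamma_b$, is on the side opposite to $\gamma_{b'}$. The boundary of the piece $W_b\cap\{a\geq b'\}$ misses $\R\times Q$, so the part $w$ of this piece over $S^1\times(t,t')$ is an $(\varepsilon,t,t')$-curve. The bottom circles other than $\gamma_{b'}$ are contractible in $N$. Hence $\kappa(w)$ has winding number $\pm1$.

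Finally, apply Stokes' theorem to the part $\{z\leq\tau\}$ of the piece. It shows that $\Lambda_w(\tau)$ is the energy of this part, plus the length of its bottom, minus the length of its top. The sum of the first two terms lies in $[0,\varepsilon]$, and so does the length of the top.
\end{proof}

Comparing with these curves, we show that no positive flux comes from infinity.

\begin{prop}\label{prop:flux}
For all $A,\delta>0$ and $0\leq t<t_1$, there is $t'>t_1$ such that every $(A,t,t')$-curve $u$ satisfies $\Lambda_u(\tau)<\delta$ for all regular $\tau\leq t_1$.
\end{prop}

\begin{proof}
Let $m_0$ be given by Lemma~\ref{lem:winding}, and choose $\varepsilon\leq A$ with $(3m_0+1)\varepsilon<\delta$. For every large $t'$, Lemmas~\ref{lem:reference} and~\ref{lem:winding} provide an $(\varepsilon,t_\varepsilon,t')$-curve $w$ with $\kappa(w)=\pm\ee$ and $|\Lambda_w|\leq\varepsilon$, where $t_\varepsilon$ does not depend on $t'$. By \eqref{eq:far} and Lemma~\ref{lem:area}(i), there are $t_2>\max(t_1,t_\varepsilon)$ and $C$ such that, for all large $t'$, both $u$ and $w$ have area at most $C$ over $Y_{[t_2,t_2+1]}$. Take $\Omega=f\,\ud\lambda+\zeta$ from Lemma~\ref{lem:form}, with $\zeta$ supported in this set and $|\zeta|\leq\varepsilon/C$. Now fix a large $t'$ beyond the support of $\Omega$.

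For $v\in\{u,w\}$ and a regular value $\tau$ between $\max(t_1,t_\varepsilon)$ and $t_2$, put
\[
 \mathcal{I}(v):=\Lambda_v(\tau)+\int_{\{z\geq\tau\}}v^*\Omega .
\]
This number is a linear function of $\kappa(v)$. Indeed, integrating $\Omega-\ud\lambda$ in the $z$-direction gives a continuous primitive $\beta$ of $\Omega$ that equals $\lambda$ for $z\leq t_2$. Beyond the support of $\Omega$, the form $\beta$ is closed and defines a class in $H^1(T^2;\R)$. Stokes' theorem, applied to mollifications of $\beta$, gives $\mathcal{I}(v)=\langle[\beta],\kappa(v)\rangle$.

Since $0\leq f\leq1$, we have $|\mathcal{I}(w)|\leq|\Lambda_w(\tau)|+\En(w)+\varepsilon\leq3\varepsilon$. Since $u^*(f\,\ud\lambda)\geq0$,
\[
 \Lambda_u(\tau)\leq\mathcal{I}(u)+\varepsilon\leq m_0|\mathcal{I}(w)|+\varepsilon<\delta .
\]
We conclude by monotonicity of $\Lambda_u$.
\end{proof}

For the plane, we need a version of Theorem~\ref{thm:trapintro} in which the metric may vary slowly outside $E$. It implies Theorem~\ref{thm:trapintro}, because any piece in $\R\times Y$ is, after a translation, a piece in a neck of rate $0$.

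\begin{thm}\label{thm:trap}
Let $M$ be a plane or a cylinder, let $E$ be an aperiodic end and let $A>0$. There are $t_*,R,h,\eta>0$ with the following property. Consider a neck on $M$ of rate $\eta$ such that $G_a$ is independent of $a$ over $E$, and which agrees with $F$ over $S^1\times[0,R]$ at all levels. If a piece between $b'$ and $b$ has a top of length at most $A$ lying over $\{z>t_*\}$, then it lies over $\{z>0\}$ at all levels $\geq b'+h$.
\end{thm}

\begin{proof}
Using \eqref{eq:far}, choose $0<t_0<t_1<t_2$ with
\[
 \phi_{[0,2A]}(Y_{[t_0,\infty)})\subset Y_{(0,\infty)},\qquad\phi_{[0,2A]}(Y_{\{t_1\}})\subset Y_{(t_0,t_2)}.
\]
Let $\delta$ be given by Lemma~\ref{lem:area} for $2A$, $Y_{\{t_1\}}$ and $Y_{(t_0,t_2)}$. By Proposition~\ref{prop:flux}, there is $t_*>t_2+1$ such that all $(2A,t_0,t_*)$-curves satisfy $\Lambda(\tau)<\delta/2$ for $\tau\leq t_2+1$. Put $Q:=Y_{[t_0,t_*]}$ and choose $R$ with $\phi_{[0,2A]}(Q)\subset Y_{(0,R)}$. Let $h$ be given by Lemma~\ref{lem:area} for $2A$, $Q$ and $Y_{(0,R)}$. Finally, choose $\eta$ such that $2A\eta h<\min(A,\delta/2)$.

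Consider a piece as in the statement; we may assume $b-b'\geq h$. By \eqref{eq:rate}, Stokes' theorem and Gronwall's lemma, its slices at levels in $[b-h,b]$ have length at most $e^{\eta h}A\leq2A$. Its energy between these levels is at most $A+2A\eta h\leq2A$. By Lemma~\ref{lem:area}(iii), there is a regular level $b_1\in(b-h,b-1)$ whose slice misses $Q$. Let $\Sigma$ be the part of the piece above $b_1$. Over $S^1\times(t_0,t_*)$, it is a $(2A,t_0,t_*)$-curve.

Take a regular value $\tau\in(t_2,t_2+1)$ of $z$. The surface $\Sigma\cap\{z\leq\tau\}$ does not meet the top, and its bottom contributes negatively in Stokes' formula. By \eqref{eq:rate}, its energy is at most
\[
 \Lambda(\tau)+2A\eta h<\delta .
\]
By Lemma~\ref{lem:area}(ii), applied with $I=\R$, the piece $\Sigma$ misses $\R\times Y_{\{t_1\}}$. Each component of $\Sigma$ meets the top, so $\Sigma$ lies over $\{z>t_1\}$. Its bottom misses $Q$, and hence lies over $\{z>t_*\}$. This bottom has length at most $A$, because $G_a$ is independent of $a$ over $E$. We can therefore start again from the level $b_1<b-1$, and repeat until we reach a level below $b'+h$.
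\end{proof}

The statement remains true if $t_*$, $R$ or $h$ is increased.

\section{The case of the cylinder}\label{se:cylinder}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $M\simeq S^1\times\R$]
Suppose that the closed geodesics lie in a compact set. Then $M$ is the union of two aperiodic ends $E_\pm$ and a compact annulus $K$ between them. Let $\vartheta:=\pi^*\ud\theta$, and let $C_0$ be the maximum of $|\vartheta|$ on the part of $Y$ over $K$. Put $\varepsilon:=1/(32C_0)$, and take homotopic loops $\alpha_\pm\subset E_\pm$ from Lemma~\ref{lem:short}(ii). With $C$ as in \eqref{eq:Bangert}, fix $n$ so large that
\begin{equation}\label{eq:n}
 A:=4(n\varepsilon+C)\quad\text{satisfies}\quad n>4C_0A .
\end{equation}
Take $t_*,R,h$ for which Theorem~\ref{thm:trap} holds in both ends. Let $Q$ be the union of the sets $Y_{[0,t_*]}$ of the two ends, and let $M_t$ be the complement in $M$ of the two sets $\{z>t\}$. Increase $R$ and $h$ so that Lemma~\ref{lem:area} applies to $A$ and $Q$, with $U$ lying over $M_R$.

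Join $\alpha_\pm$ to loops outside $M_{R+1}$ through loops of length less than $\varepsilon$. Take the $n$-th iterates of these two homotopies and connect them by \eqref{eq:Bangert}. Define $G$ by \eqref{eq:cut}, now with $\chi=1$ on $M_R$ and $\chi=0$ outside $M_{R+1}$. For small $\nu$, the homotopy extends to a family of loops of $G$-length at most $A/4$ joining $n$-fold circles in the two ends. Take a neck with $G_a=G$, of height $L=2h+2$, that agrees with $F$ over $M_R$. Apply Proposition~\ref{prop:family} with $\ell_0=1$.

Every $u\in\Mod$ has a quiet level $b$ in $I:=(h+1,2h+1)$. If $\gamma_b$ lay over $K$, so would the piece $W_b\cap\{a\geq b-1\}$, and \eqref{eq:class} would give $n\leq2C_0A$. This is excluded by \eqref{eq:n}, so $\gamma_b$ lies outside the annulus $M_{t_*}$. By Lemma~\ref{lem:sides}, there are $u\in\Mod$ and levels $b_1<b_2$ in $I$ such that $\gamma_{b_1}$ and $\gamma_{b_2}$ lie over the parts $\{z>t_*\}$ of different ends. Choose a regular level $b'\in(0,1)$. The piece $W_{b_2}\cap\{a\geq b'\}$ has top $\gamma_{b_2}$, and it contains $\gamma_{b_1}$ at a level above $b'+h$. This contradicts Theorem~\ref{thm:trap}.
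\end{proof}

\section{The case of the plane}\label{se:plane}

In the plane, the main loop could change its winding number by splitting off a circle that surrounds the origin and bounds a disc. We prevent this by making a disc of $M$ very large at the bottom of the neck.

Let $M\simeq\R^2$, and suppose that its closed geodesics lie in a compact set. Then $M$ is the union of an aperiodic end $E$ and a compact disc $K$ with the same boundary. The image of $\ee$ generates $H_1(Y)\simeq\Z$. Fix a closed one-form $\vartheta$ on $Y\simeq P$ with $\langle\vartheta,\ee\rangle=1$, and let $C_0$ be the maximum of $|\vartheta|$ over $K$. Put $\varepsilon:=1/(32C_0)$. Take $\alpha_+$ from Lemma~\ref{lem:short}(ii), let $\alpha_-$ be a constant loop, and choose $n$ and $A$ as in \eqref{eq:n}.

Let $t_*,R,h,\eta$ be given by Theorem~\ref{thm:trap}. By Lemma~\ref{lem:winding}, we can increase $t_*$ so that every $(A,0,t_*)$-curve has its class in $\Z\ee$. Put $Q:=Y_{[0,t_*]}$, and increase $R$ and $h$ so that Lemma~\ref{lem:area} applies to $A$ and $Q$, with $U$ lying over $\{z\leq R\}$. As in Section~\ref{se:cylinder}, we get a metric $G$, equal to $F$ on $\{z\leq R\}$, and a family of loops of $G$-length at most $A/4$ from a constant loop to an $n$-fold circle in the flat part of $E$.

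Let $D$ be a closed coordinate disc of radius $1$ in the interior of $K$, on which we take $|\cdot|$ to be Euclidean. Let $D'$ be the concentric open disc of radius $1/2$. For a large number $k$, to be fixed below, let $G^+$ be a metric equal to $G$ on $E$ and to $k|\cdot|$ on $D$. For $L$ large enough, depending on $k$, there is a neck of height $L$ and rate $\eta$ such that:
\begin{itemize}
\item $G_a=G$ over $E$, and the neck agrees with $F$ over $S^1\times[0,R]$ at all levels;
\item for $a\geq L-2h-1$ we have $G_a=G$, and the neck agrees with $F$ over $\{z\leq R\}$;
\item for $a\leq h+3$ we have $G_a=G^+$, and over $D$ the structure $J$ is the pull-back, by $(q,p)\mapsto(kq,p/k)$, of a fixed structure on $T^*\R^2$ that is invariant under translations of $\R^2$.
\end{itemize}
Let $\ell_0>0$ be a lower bound for the Riemannian length of the non-contractible loops of $M\setminus D'$, and let $\Mod$ be given by Proposition~\ref{prop:family}. For loops in $E$, the winding number around $D'$ is the winding number defined earlier.

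\begin{lem}\label{lem:disc}
The following holds if $k$ is large enough. Let $u\in\Mod$ be tall, let $b\in(L-2h-1,L-1)$ be regular, and let $\gamma$ be a circle of $W\cap\{a=b\}$ lying over $\{z>t_*\}$. Let $V$ be the component of $W\cap\{a\leq b\}$ bounded by $\gamma$, which is either $W_b$ or a disc. Then $V$ lies over $\{z>0\}$ at all levels $\geq h+1$, and $\pi(u(V))$ misses $D'$.
\end{lem}

\begin{proof}
The first claim is Theorem~\ref{thm:trap}, applied to the part of $V$ above a regular level in $(0,1)$. Let $b'\in(h+1,h+2)$ be regular. By the first claim, the slice of $V$ at $b'$ lies over $E$ and has length at most $A$. So $V':=V\cap\{a\leq b'\}$ has symplectic area at most $e^{h+2}A$. Every component of $V'$ meets this slice, and the rest of $\partial V'$ lies on the zero section.

If the projection of $V'$ met $D'$, it would cross the annulus $D\setminus D'$. In the coordinates $(kq,p/k)$, this annulus has width $k/2$, and the geometry of $\{a\leq h+3\}$ over it does not depend on $k$. Applying monotonicity to a chain of disjoint balls, we would find that $V'$ has area at least $ck$, with $c>0$ independent of $k$. This is impossible for large $k$.
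\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $M\simeq\R^2$]
Put $I:=(L-h-1,L-1)$. Let $\mathcal{P}$ be the set of tall $u\in\Mod$ having a regular level $b\in I$ at which $\gamma_b$ lies over $\{z>t_*\}$ and has winding number $n$. This set is open. By Proposition~\ref{prop:family}(ii) and (iii), it contains every pair with $\sigma=1$ and none with $\sigma=0$. We will show that it is closed, which contradicts Proposition~\ref{prop:family}(iv).

Let $u_j\in\mathcal{P}$ converge to $u$. By Lemma~\ref{lem:disc}, the loops $u_j(0,\cdot)$ miss $D'$ and wind $n$ times around it. The same holds for $u(0,\cdot)$, so $u$ is tall. Let $b\in I$ be a quiet level for $u$. If $\gamma_b$ lies over $\{z>t_*\}$, it has winding number $n$ by Lemma~\ref{lem:disc}, and $u\in\mathcal{P}$.

Otherwise $\gamma_b$ lies over the interior of $K$, and \eqref{eq:class} gives $|\int_{\gamma_b}\vartheta|\leq2C_0A$. Both facts remain true for the main loop of $u_j$ at level $b$ when $j$ is large. From now on we work with such a $u_j$. Choose a quiet level $b'$ with $[b'-1,b']\subset(L-2h-1,L-h-1)$, and consider the piece $\Sigma:=W_b\cap\{a\geq b'\}$. Its bottom splits into a part $\Gamma_K$ over $K$ and a part $\Gamma_\infty$ over $\{z>t_*\}$. The piece between $b'-1$ and $b'$ with top $\Gamma_K$ lies over $K$, so $|\int_{\Gamma_K}\vartheta|\leq2C_0A$.

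Apply Lemma~\ref{lem:disc} to the main loop that witnesses $u_j\in\mathcal{P}$. It shows that $\gamma_{b'}$ lies over $E$, hence belongs to $\Gamma_\infty$, and that it has winding number $n$. By the same lemma, the other circles of $\Gamma_\infty$ bound discs that miss $D'$, so they have winding number $0$. Thus $\Gamma_\infty$ has winding number $n$. Over $S^1\times(0,t_*)$, the piece $\Sigma$ is an $(A,0,t_*)$-curve of class $-[\Gamma_\infty]$. By the choice of $t_*$, it follows that $[\Gamma_\infty]=n\ee$. The top and the bottom of $\Sigma$ are homologous in $P$, so
\[
 n=\int_{\Gamma_\infty}\vartheta=\int_{\gamma_b}\vartheta-\int_{\Gamma_K}\vartheta\leq4C_0A .
\]
This contradicts \eqref{eq:n}. The second case does not occur, and $\mathcal{P}$ is closed.
\end{proof}

\section{The other surfaces}\label{se:other}

The remaining cases only require minimization, as in \cite{Tho78}.

\begin{proof}[End of the proof of Theorem~\ref{thm:main}]
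A finite cover of $M$ is complete and has finite area, and it is enough to prove the theorem for such a cover. We may thus assume that $M$ is orientable, which settles the M\"obius band, and that it is neither a plane nor a cylinder.

We may also assume that $M$ has positive genus. Otherwise $M$ contains a pair of pants whose three complementary components are unbounded. There is then a homomorphism $H_1(M)\to\Z/3\Z$ equal to $1$ on its three boundary circles, and the associated cover contains a torus with three holes. So let $\beta$ and $\beta'$ be loops with intersection number $1$. Every loop whose intersection number with $\beta'$ is $1$ meets $\beta'$. By completeness, its free homotopy class therefore contains a shortest loop, which is a closed geodesic.

Suppose that all closed geodesics lie in a compact subsurface $K$. The integral classes having intersection number $1$ with $\beta'$ span $H_1(M;\R)$, and they all come from $K$. Hence $M$ has finite type. Passing to a double cover if necessary, we may assume that it has at least two ends. There is then a closed one-form $\omega$ on $M$ with period $1$ around a given end. Choose $C_0$ with $\omega\leq C_0F$ over $K$. By Lemma~\ref{lem:short}(i), this end contains a loop $\alpha$ of winding number $1$ and length less than $1/(2C_0)$ that is disjoint from $\beta'$. Join $\alpha$ to $\beta$ by a fixed path, and let $c_n$ be a shortest loop homotopic to $\alpha^n\beta$. It is a closed geodesic, so it lies in $K$, and
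\[
 n+\int_\beta\omega=\int_{c_n}\omega\leq C_0\operatorname{length}(c_n)\leq\frac n2+O(1).
\]
This is false for large $n$.
\end{proof}

\end{document}
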